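# Trace Functions over Primes in $\mathbb F_q[T]$, Acyclicity at Infinity, and Polar Ranks

Claude

*Autonomous unpublished manuscript*

## Abstract

We bound the dimension of the locus where a natural family of sheaves on $(\mathbb P^1)^n$ fails to be locally acyclic. We also bound the Betti numbers of its isotypic parts under the symmetric group, with constants exponential in $n$. Both results hold in every characteristic.

We apply them to trace functions with squarefree modulus in $\mathbb F_q[T]$, for $q$ large and fixed. When the underlying sheaves are tame at infinity, we obtain the optimal exponent $1/2+\varepsilon$ for sums over primes, and for sums against the Möbius function, divisor functions and coefficients of tame Galois representations. The length of the sum may be an arbitrarily small power of the modulus. For the Möbius function, the exponent of Sawin and Shusterman was at best $1-1/(2p)$. For Kloosterman sums of rank $k$ prime to $p$ we obtain the exponent $1/2+1/(2k)+\varepsilon$, which is optimal for the divisor function $d_k$.

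**Contents.** 1. Introduction. 2. Main results. 3. Acyclicity at infinity. 4. Polar ranks. 5. Sums of trace functions.

## 1. Introduction

### 1.1. Trace functions

Sums of a trace function over primes are expected to exhibit square-root cancellation, but the methods used to estimate them fall well short of this.

Let $q$ be a power of a prime $p$, and let $\mathbb F$ be an algebraic closure of $\mathbb F_q$. Sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves, with $\ell\ne p$. Weights refer to a fixed isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. We write $\mathcal L_\psi$ for the Artin–Schreier sheaf of a nontrivial character $\psi$ of $\mathbb F_p$.

Let $g\in\mathbb F_q[T]$ be monic and squarefree of degree $m\ge1$, and put $|g|=q^m$. For each prime $\pi\mid g$, let $\mathcal F_\pi$ be a sheaf on the affine line over $\mathbb F_q[T]/(\pi)$, mixed of weights $\le0$ and without finitely supported sections. Following [SS22], the product of their Frobenius traces,
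$$t(f)=\prod_{\pi\mid g}t_{\mathcal F_\pi}(f\bmod\pi),$$
is called a *trace function modulo $g$*. It is *infinitame* if every $\mathcal F_\pi$ is tamely ramified at $\infty$. Wild ramification at finite points is allowed. The basic examples are $e(a\bar f/g)$ and $\chi(f+a)$, where $e$ is the standard additive character of $\mathbb F_q((1/T))$, $\bar f$ is the inverse modulo $g$, and $\chi$ is a Dirichlet character.

Let $r\ge1$ be an upper bound for the ranks of the $\mathcal F_\pi$, and $c$ an upper bound for their conductors
$$\sum_{x\in\mathbb A^1(\mathbb F)}\big(\operatorname{rank}\mathcal F_\pi-\dim(\mathcal F_\pi)_x+\operatorname{Swan}_x\mathcal F_\pi\big).$$
Let $\langle t\rangle$ be the mean of $t$ over the invertible classes modulo $g$. For $n\ge1$ we put $X=q^n$. The symbol $\sum^*_f$ denotes a sum over monic $f$ of degree $n$ prime to $g$.

### 1.2. The square-root problem

Let $\mu$ and $\Lambda$ be the Möbius and von Mangoldt functions. Expanding $t$ in Dirichlet characters and applying the Riemann hypothesis loses a factor $|g|^{1/2}$, and gives nothing once $|g|\ge X$. The problem is to avoid this loss.

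**Question 1.2.1.** Fix $\varepsilon,A>0$ and $r,c$, and let $q$ be large in terms of these. Do the estimates
$$\sum\nolimits^*_f\mu(f)t(f)\ll X^{1/2+\varepsilon},\qquad \sum\nolimits^*_f\Lambda(f)t(f)=\langle t\rangle X+O(X^{1/2+\varepsilon})$$
hold for all infinitame $t$ with $|g|\le X^A$?

Over $\mathbb Z$, with prime modulus, Fouvry, Kowalski and Michel [FKM] obtain a power saving when the length exceeds the power $3/4+\varepsilon$ of the modulus. For $\mu$, Korolev and Shparlinski [KS] obtain a nontrivial bound beyond the power $1/2+\varepsilon$.

Over $\mathbb F_q[T]$, the closest result is due to Sawin and Shusterman [SS22, Theorem 1.13 and its corollaries]. They take $g$ prime, $p$ odd and $q$ a large power of $p$. They save at most $X^{1/(2p)}$ in the Möbius sum, and deduce power savings for sums over primes. For $t(f)=e(a\bar f/g)$, any odd $q$ and any modulus, Bagshaw [Ba] bounds the Möbius sum by $X^{15/16+\varepsilon}+X^{2/3+\varepsilon}|g|^{1/4}$.

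Near square-root cancellation is known in two neighbouring situations. One is that of unweighted sums of trace functions [SS22, SS25]. The other is that of arithmetic functions in a single residue class modulo $g$ [Sa2].

We answer Question 1.2.1 affirmatively. There is no condition on $p$, and prime fields are included.

### 1.3. Factorization functions and the type at infinity

Our result allows more general weights, and some wild ramification at infinity.

Let $N\in\mathbb F_q[T]$ be squarefree and prime to $g$. Let $\mathcal E$ be a lisse sheaf of rank $d\geq 1$ on $\mathbb A^1_{\mathbb F_q}-\{N=0\}$, pure of weight $0$ and everywhere tamely ramified. We extend it by zero to $\mathbb A^1$. Put $\Lambda_{\mathcal E}(P^j)=\deg P\cdot\operatorname{Tr}(\mathrm{Frob}_P^j;\mathcal E)$ for prime powers, and $\Lambda_{\mathcal E}=0$ elsewhere.

Let $M_n\simeq\mathbb A^n$ be the space of monic polynomials of degree $n$, and let $\sigma:\mathbb A^n\to M_n$ send $(x_i)$ to $\prod(T-x_i)$. For a representation $\rho$ of $\mathfrak S_n$, put
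$$\mathcal M_{\rho,\mathcal E}=(\sigma_*\mathcal E^{\boxtimes n}\otimes\rho)^{\mathfrak S_n}.$$
Its trace function is
$$F_{\rho,\mathcal E}(f)=\frac1{n!}\sum_{\gamma\in\mathfrak S_n}\operatorname{Tr}\rho(\gamma)\sum_{\substack{f=\prod_O f_O\\ \deg f_O=|O|}}\ \prod_O\Lambda_{\mathcal E}(f_O),$$
where $O$ runs over the cycles of $\gamma$.

For $\mathcal E$ trivial these are the factorization functions of [Sa1, Sa2]. In general, let $\lambda_{\mathcal E}$ and $\mu_{\mathcal E}$ be the Dirichlet coefficients of $L(s,\mathcal E)$ and of its inverse. Newton's identities give
$$\lambda_{\mathcal E}=F_{1,\mathcal E},\qquad \mu_{\mathcal E}=(-1)^nF_{\mathrm{sgn},\mathcal E},\qquad \Lambda_{\mathcal E}=\sum_{i=0}^{n-1}(-1)^iF_{\wedge^i\mathrm{std},\mathcal E}.\tag{1}$$
For $N=1$ and $\mathcal E$ trivial of rank $k$, we have $\lambda_{\mathcal E}=d_k$.

**Definition 1.3.1.** Let $k\in\{2,3,\dots\}\cup\{\infty\}$. We say that $t$ is *of type $k$* if there is an integer $b\geq 1$ prime to $p$ with the following property. After pullback by $\tau\mapsto\tau^b$, every irreducible constituent of the inertia representation of each $\mathcal F_\pi$ at $\infty$ is the product of a tame character and some $\mathcal L_\psi(Q(\tau))$, where $Q\in\mathbb F[\tau]$ and $\deg Q\le b/k$.

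We may assume that all exponents occurring in $Q$ are prime to $p$, and we may replace $b$ by any multiple prime to $p$. Type $\infty$ means infinitame.

**Remark 1.3.2.** If $r<p$ and all slopes at $\infty$ are at most $1/k$, then $t$ is of type $k$. Indeed, wild inertia then acts through characters. Each irreducible constituent is therefore induced from a character along a tame cover of some degree $b<p$. This character has Swan conductor at most $b/k<p$, so it is an Artin–Schreier character up to a tame factor.

## 2. Main results

Throughout, $t$ is of type $k$. We put $\delta=\lceil n/k\rceil$, with $\delta=0$ if $k=\infty$, and
$$B=3^{\deg N}(6d)^n(4r+2c)^m\dim\rho.$$

**Theorem 2.0.1.** *For every $q$, and for $F=F_{\rho,\mathcal E}$,*
$$\Big|\sum\nolimits^*_fF(f)t(f)-\langle t\rangle\sum\nolimits^*_fF(f)\Big|\le 2B\,q^{(n+\delta+1)/2}.$$

**Corollary 2.0.2.** *We have*
$$\Big|\sum\nolimits^*_f\mu(f)t(f)\Big|\le3\cdot6^n(4r+2c)^mq^{(n+\delta+1)/2},$$
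$$\Big|\sum\nolimits^*_f\Lambda(f)t(f)-\langle t\rangle q^n\Big|\le2\cdot12^n(4r+2c)^mq^{(n+\delta+1)/2}.$$
*In particular, the estimates of Question 1.2.1 hold as soon as $q^\varepsilon\ge12(4r+2c)^A$, with implied constant $3\sqrt q$.*

The corollary is deduced in §5.1.

**Remark 2.0.3.** The exponent $1/2$ is optimal, as one sees by taking for $t$ a Dirichlet character whose $L$-function has a zero on the critical line. For finite $k$, the exponent $1/2+1/(2k)$ in Theorem 2.0.1 is also optimal (Proposition 5.1.3). We do not claim that it is optimal for $\mu$ or $\Lambda$.

*Proof of Theorem 2.0.1.* For an invertible class $\alpha$ modulo $g$, put
$$S(\alpha)=\sum\nolimits^*_fF(f)t(\alpha f).$$
The mean of $S$ is $\langle t\rangle\sum^*_fF(f)$. The theorem compares $S(1)$ with this mean, so it follows from the next proposition, which is proved in §5. ∎

**Proposition 2.0.4.** *There is a number $S_0$ such that $|S(\alpha)-S_0|\le Bq^{(n+\delta+1)/2}$ for all $\alpha$.*

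### 2.1. Two geometric results

Let $G$ be the Weil restriction of $\mathbb G_m$ from $\mathbb F_q[T]/(g)$ to $\mathbb F_q$. Let $R\subset\mathbb F$ be the set of roots of $g$, so that $G_{\mathbb F}=\mathbb G_m^R$. For a root $y$ of $\pi$, let $\mathcal F_y$ be the base change of $\mathcal F_\pi$ along $T\mapsto y$, with its stalk at $0$ replaced by zero. The product $\boxtimes_y\mathcal F_y$ descends, by tensor induction, to a sheaf $\mathcal T$ on $G$. It is mixed of weights $\le0$ and has trace function $t$.

Put $U=\mathbb A^1-\{gN=0\}$. On $G\times U^n$, with coordinates $(\alpha,x)$, consider the $\mathfrak S_n$-equivariant sheaf
$$\mathcal G=\mathcal E^{\boxtimes n}\otimes\mathcal T\big(\alpha\,\sigma(x)\big),$$
and extend it by zero to $G\times(\mathbb P^1)^n$. Here and below, $\mathcal T(h)$ denotes the pullback of $\mathcal T$ by $h$. Let $\mathrm{pr}$ be the projection to $G$, and put
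$$K=(R\mathrm{pr}_*\mathcal G\otimes\rho)^{\mathfrak S_n}.$$
Its trace function is $S$, and its geometric stalks are
$$K_\alpha=R\Gamma_c\Big(M_n,\ \mathcal M_{\rho,\mathcal E}\otimes\bigotimes_{y\in R}\mathcal F_y(\alpha_yf(y))\Big).\tag{2}$$

**Theorem 2.1.1** (§3). *The sheaf $\mathcal H^i(K)$ is lisse on $G$ for $i\ge n+\delta+2$.*

**Theorem 2.1.2** (§4). *For every $\alpha\in G(\mathbb F)$, we have $\sum_i\dim H^i(K_\alpha)\le B$.*

The general plan behind the first theorem is that of [Sa1, Sa2, SS25]: deform the sum, compactify, and confine the vanishing cycles. The passage to ordered roots comes from [Sa1, Sa2]. Our deformation is multiplicative. For finite $k$, the decisive point is a dimension bound proved with valuations (Lemma 3.1.1).

For the second theorem we use ranks of Fourier transforms of generic linear sections, which we call *polar ranks*. On the line they are the rank and the Fourier conductor used in [SS22]. They are also related to the complexity of [SFFK], whose constants grow too fast with the dimension for our purpose. We evaluate them by an equivariant trace formula of Ye [Ye].

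## 3. Acyclicity at infinity

In this section we work over $\mathbb F$. We call a sheaf on a $G$-scheme *acyclic* on an open set if its vanishing cycles are zero there, after every base change to a strictly henselian trait over $G$.

This property is étale local. It is preserved by extensions, direct summands, finite direct images, and tensor products with lisse sheaves. It can be checked on the reduction of a torsion-free integral model. Finally, if $(\mathrm{pr},\theta):W\to G\times\mathbb A^n$ is étale, then $\theta^*\mathcal A$ is acyclic for every constructible $\mathcal A$ on $\mathbb A^n$ [De1, Th. finitude, 2.16].

### 3.1. A bound on the dimension

**Lemma 3.1.1.** *Let $J\subset\mathbb F$ be finite and nonempty, let $\kappa_y\in\mathbb F^\times$ for $y\in J$, and let $a,b,k$ be positive integers with $ka\le b$. Let $D$ be the constructible set of those $x\in(\mathbb A^1-J)^\nu$ for which there exist $(\beta_y)_{y\in J}$ with*
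$$\beta_y^b=\kappa_y\prod_i(y-x_i)^a\quad(y\in J),\qquad\sum_{y\in J}\frac{\beta_y}{x_i-y}=0\quad(1\le i\le\nu).$$
*Then $\dim D\le\nu/k$.*

*Proof.* Suppose not. Partition $D$ according to the coincidences $x_i=x_j$, and take a part of dimension $>\nu/k$. At most $\nu/k$ values occur $k$ times or more among the $x_i$. Hence this part contains an irreducible curve along which those values are constant.

Let $x$ be a geometric generic point of the curve, with coordinates in an algebraically closed field $\Omega$, and take $\beta_y\in\Omega^\times$ as in the statement. Put $n_z=\#\{i:x_i=z\}$. Some $x_i$ lies outside $\mathbb F$, and $n_z<k$ for all $z\notin\mathbb F$. Write
$$\sum_{y\in J}\frac{\beta_y}{T-y}=\eta\,\frac{\prod_z(T-z)^{o_z}}{\prod_{y\in J}(T-y)},\qquad \eta\in\Omega^\times,\quad o_z\ge1.$$
There are at most $|J|-1$ zeros $z$. They lie outside $J$ and include all the $x_i$. Comparing residues at $y$ gives
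$$\eta^b\prod_{z\notin\mathbb F}(y-z)^{\Delta_z}\in\mathbb F^\times,\qquad\Delta_z=bo_z-an_z.$$
For $z\notin\mathbb F$ we have $\Delta_z\ge b-a(k-1)>0$.

Choose $y_0\in J$, a zero $z_0\notin\mathbb F$, and a valuation $v$ of $\Omega$, trivial on $\mathbb F$, with $v(y_0-z_0)>0$. Then $\sum_{z\notin\mathbb F}\Delta_zv(y-z)$ does not depend on $y\in J$. Neither do its terms with $v(z)<0$. The remaining terms are nonnegative, and their sum is positive for $y=y_0$.

So for every $y\in J$ there is a zero $z$ with $v(y-z)>0$. Different $y$ require different $z$. This gives $|J|$ distinct zeros, a contradiction. ∎

### 3.2. Local coordinates

Let $\partial\subset(\mathbb P^1)^n$ be the ample divisor where some $x_i$ equals $\infty$. Let $\Sigma\subset G\times(\mathbb P^1)^n$ be the complement of the largest open set on which $\mathcal G$ is acyclic.

**Proposition 3.2.1.** *Let $\alpha^0\in G(\mathbb F)$. If $k=\infty$, then $\Sigma_{\alpha^0}\cap\partial$ is empty. Otherwise it has dimension at most $(n-1)/k$.*

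*Proof.* Choose torsion-free integral models of $\mathcal E$ and the $\mathcal F_y$, over a sufficiently large coefficient ring, and denote reduction by a bar. Take $b$ as in Definition 1.3.1. Enlarge it so that it kills the reductions of the tame characters occurring there. Then, on a punctured étale neighbourhood of $\tau=\infty$, the sheaf $\overline{\mathcal F}_y(\tau^b)$ is a successive extension of sheaves $\mathcal L_\psi(Q(\tau))$. Here $Q$ lies in a finite list, and either $Q=0$, or $\deg Q$ is prime to $p$ and at most $b/k$.

Let $\xi=(\alpha^0,x^0)$ be a closed point with $x^0\in\partial$. Partition $\{1,\dots,n\}$ into the sets
$$I_U=\{i:x_i^0\in U\},\qquad I_z=\{i:x_i^0=z\}\quad(z\in\mathbb P^1-U).$$
By hypothesis $I_\infty\ne\emptyset$. Pass to the finite cover $x_i=\zeta_i^{-b}$, $i\in I_\infty$. The point $\xi$ has a single preimage, which we also call $\xi$, and $\mathcal G$ is a direct summand of the direct image of its pullback. To show that $\xi\notin\Sigma$, it therefore suffices to show that the pullback of $\overline{\mathcal G}$ is acyclic near $\xi$.

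Put $Z=\prod_{i\in I_\infty}\zeta_i$. The argument of $\mathcal F_y$ is
$$\alpha_y\prod_i(y-x_i)=u_yZ^{-b}\prod_{i\in I_y}(y-x_i),$$
where
$$u_y=\alpha_y\prod_{i\notin I_y\cup I_\infty}(y-x_i)\prod_{i\in I_\infty}(y\zeta_i^b-1)$$
is a unit near $\xi$.

*Roots $y$ with $I_y\ne\emptyset$.* Choose one $i\in I_y$, and replace the coordinate $x_i$ by $u_y(y-x_i)$. At $\xi$ this only multiplies $dx_i$ by a nonzero scalar, so we still have étale coordinates relative to $G$. The argument of $\mathcal F_y$ is now a function of the coordinates indexed by $I_y\cup I_\infty$ alone.

*Roots $y$ with $I_y=\emptyset$.* Choose, étale locally, a unit $v_y$ with $v_y^b=u_y$. The argument of $\mathcal F_y$ is $(v_y/Z)^b$, and $Z/v_y$ is a regular function vanishing at $\xi$. Near $\xi$, the tensor product of these factors is therefore a successive extension of sheaves $\mathcal L_\psi(\Phi)$, extended by zero, with
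$$\Phi=\sum_{y:\,I_y=\emptyset}Q_y(v_y/Z).$$

Each factor $\overline{\mathcal E}(x_i)$ is lisse near $\xi$, unless $x_i^0$ is $\infty$ or a root of $N$. In those cases it depends on a coordinate that we do not change. Consequently a graded piece with all $Q_y=0$ is, up to a lisse factor, pulled back from the space of coordinates, and so is acyclic. This settles the case $k=\infty$.

For any other piece, let $a=\max_y\deg Q_y$. Let $J$ be the set of $y$ attaining the maximum, and let $c_y$ be the corresponding leading coefficients. Then $\Phi=H/Z^a$, where $H$ is regular and
$$H\equiv\sum_{y\in J}c_yv_y^a\pmod Z.$$
If $\partial H/\partial x_i(\xi)\ne0$ for some $i\in I_U$, we replace the coordinate $x_i$ by $H$. The piece is again a pullback up to a lisse factor, hence acyclic near $\xi$.

Thus, if $\xi\in\Sigma$, there is a piece for which all these derivatives vanish. Put $\beta_y=c_yv_y(\xi)^a$. For $i\in I_U$ and $y\in J$ we have
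$$\frac{\partial H}{\partial x_i}(\xi)=\frac ab\sum_{y\in J}\frac{\beta_y}{x_i^0-y},\qquad\beta_y^b=\kappa_y\prod_{i\in I_U}(y-x_i^0)^a.$$
Here $a/b\ne0$ in $\mathbb F$. The constant $\kappa_y\in\mathbb F^\times$ depends only on $\alpha^0$, the partition and the $Q_y$. There are finitely many choices for the last two, and $|I_U|\le n-1$. Lemma 3.1.1 completes the proof. ∎

### 3.3. Cohomology in high degree

*Proof of Theorem 2.1.1.* Since $\partial$ is ample, Proposition 3.2.1 shows that $\Sigma_\alpha$ is finite if $k=\infty$. Otherwise it has dimension at most $\lfloor(n-1)/k\rfloor+1=\delta$. By semicontinuity, all fibres of the proper map $\Sigma\to G$ have dimension at most $\delta$.

Take a strictly henselian trait over $G$, and let $\mathcal V$ be the complex of vanishing cycles of $\mathcal G$. On each fibre, $\mathcal G[n]$ lies in ${}^pD^{\le0}$. Nearby cycles are right $t$-exact [BBD, 4.4.2], so $\mathcal V[n]\in{}^pD^{\le0}$. Its support has dimension at most $\delta$, hence
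$$H^i((\mathbb P^1)^n,\mathcal V)=0\qquad(i>n+\delta).$$
The specialization maps of $R^i\mathrm{pr}_*\mathcal G$ are therefore isomorphisms for $i\ge n+\delta+2$. These sheaves are lisse, and so are the corresponding $\mathcal H^i(K)$. ∎

## 4. Polar ranks

In this section the base field is any algebraically closed field of characteristic $p$.

### 4.1. Definition and semicontinuity

Let $\mathcal B_j$ be the affine space of pairs $(\phi,l)$, where $\phi:\mathbb A^j\to\mathbb A^\nu$ is an affine map and $l$ is a linear form on $\mathbb A^j$. For a complex $P$ on $\mathbb A^\nu$, direct image with compact support along $\mathcal B_j\times\mathbb A^j\to\mathcal B_j$ defines a complex $C_j(P)$ with stalks
$$C_j(P)_{(\phi,l)}=R\Gamma_c\big(\mathbb A^j,\phi^*P\otimes\mathcal L_\psi(l)\big)[j-\nu].$$

**Lemma 4.1.1.** *Let $P$ be perverse. The generic stalk of $C_j(P)$ is concentrated in degree $0$. Its dimension $r_j(P)$ is additive in short exact sequences. Every geometric stalk of $\mathcal H^0C_j(P)$ has dimension at most $r_j(P)$.*

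*Proof.* The evaluation map $(\phi,z)\mapsto\phi(z)$ is smooth, and the relative Fourier transform preserves perversity [La, 1.3.2.3]. Hence $C_j(P)[\dim\mathcal B_j]$ is perverse, which gives the first two assertions. Perversity also implies that $\mathcal H^0C_j(P)$ has no nonzero local section with nowhere dense support. As $\mathcal B_j$ is smooth, its stalks inject into the generic stalk. ∎

We call the $r_j(P)$ the *polar ranks* of $P$. They vanish for $j>\nu$, and are unchanged by affine automorphisms and by extension of the base field. For any complex $P$, put
$$\|P\|=\sum_{i,j}r_j({}^p\mathcal H^iP).$$
This is subadditive in distinguished triangles. For $\nu=0$ it is the sum of the Betti numbers.

Let $\iota:\mathbb A^{\nu-1}\to\mathbb A^\nu$ be the inclusion of an affine hyperplane, and $\varpi:\mathbb A^\nu\to\mathbb A^{\nu-1}$ a linear projection. For $P$ perverse on $\mathbb A^{\nu-1}$, the definition gives
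$$r_0(\iota_*P)=0,\qquad r_{j+1}(\iota_*P)=r_j(P),\qquad r_j(\varpi^*P[1])=r_j(P).\tag{3}$$

### 4.2. Sections, projections and products

**Lemma 4.2.1.** *For every complex $P$ on $\mathbb A^\nu$, we have $\|\iota^*P\|\le2\|P\|$ and $\|R\varpi_!P\|\le2\|P\|$.*

*Proof.* We may assume that $P$ is perverse. Both $\iota^*P[-1]$ and $R\varpi_!P$ then have perverse cohomology only in degrees $0$ and $1$. In either case, call these perverse sheaves $P_0$ and $P_1$.

In the first case $\iota_*P_1$ is a quotient of $P$ [BBD, 4.1.10]. In the second, $\varpi^*P_1[1]$ is a quotient of $P$ [BBD, 4.2.6]. By (3), $\|P_1\|\le\|P\|$ in both cases.

Now let $(\phi,l)$ be generic for $\mathbb A^{\nu-1}$. In the first case, $r_j(P_0)$ is the dimension of the stalk of $\mathcal H^0C_j(P)$ at $(\iota\phi,l)$. In the second, it is the dimension of the stalk of $\mathcal H^0C_{j+1}(P)$ at $(\phi\times\mathrm{id},l)$. Lemma 4.1.1 gives $\|P_0\|\le\|P\|$. ∎

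Let $Q$ be perverse on $\mathbb A^1$. Then $r_0(Q)$ is its generic rank. Put $s_x(Q)=-\chi(Q_x)$, so that $s_x(Q)\le r_0(Q)$. The Grothendieck–Ogg–Shafarevich formula gives
$$r_1(Q)=\sum_{x\in\mathbb A^1}\big(r_0(Q)-s_x(Q)+\operatorname{Swan}_xQ\big)+\sum_\vartheta\max(\vartheta-1,0),\tag{4}$$
where $\vartheta$ runs over the slopes at $\infty$, with multiplicity. In particular,
$$\|\mathcal F_y\|\le r+(c+r)=2r+c.\tag{5}$$

**Lemma 4.2.2.** *For $P$ perverse on $\mathbb A^\nu$ and $Q$ perverse on $\mathbb A^1$, we have $\|P\boxtimes Q\|\le\|P\|\,\|Q\|$.*

*Proof.* Since $r_0$ is multiplicative, it suffices to show for $j\ge1$ that
$$r_j(P\boxtimes Q)\le r_j(P)r_0(Q)+r_{j-1}(P)r_1(Q).$$
After an affine change of variables on $\mathbb A^j$, a generic map to $\mathbb A^\nu\times\mathbb A^1$ has the form $(\phi,z_j)$, with $\phi$ generic. Write $l=l'+\tau z_j$, where $l'$ involves only $z_1,\dots,z_{j-1}$. Over an algebraic closure of the field of definition of $(\phi,l')$, put
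$$P'=R(z_j)_!\big(\phi^*P\otimes\mathcal L_\psi(l')\big)[j-\nu].$$
This is a generic fibre of a partial Fourier transform, so it is perverse on $\mathbb A^1$. By definition, $r_0(P')=r_{j-1}(P)$ and $r_1(P')=r_j(P)$.

The number $r_j(P\boxtimes Q)$ is the Euler characteristic of $P'\otimes Q[-1]\otimes\mathcal L_\psi(\tau z_j)$ for generic $\tau$. It is therefore given by the right side of (4) for the complex $P'\otimes Q[-1]$. We have
$$r_0(P')r_0(Q)-s_x(P')s_x(Q)\le r_0(P')\big(r_0(Q)-s_x(Q)\big)+r_0(Q)\big(r_0(P')-s_x(P')\big).$$
The other terms of (4) satisfy the analogous inequality, because a tensor product of representations of slopes $\vartheta,\vartheta'$ has slopes at most $\max(\vartheta,\vartheta')$. The total is at most $r_1(P')r_0(Q)+r_0(P')r_1(Q)$. ∎

**Proposition 4.2.3.** *Let $P$ be perverse on $\mathbb A^n$, let $Q_1,\dots,Q_m$ be perverse on $\mathbb A^1$, and let $h_1,\dots,h_m$ be affine functions on $\mathbb A^n$. Then*
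$$\sum_i\dim H^i_c\Big(\mathbb A^n,P\otimes\bigotimes_jh_j^*Q_j\Big)\le2^{n+m}\|P\|\prod_j\|Q_j\|.$$

*Proof.* Apply Lemma 4.2.2 to $P\boxtimes Q_1\boxtimes\dots\boxtimes Q_m$. Restrict to the graph of $(h_j)$ by $m$ hyperplane sections, then project $n$ times. By Lemma 4.2.1, each step costs a factor of at most $2$. ∎

### 4.3. The isotypic sheaves

The complex $\mathcal M_{\rho,\mathcal E}[n]$ is perverse, because $\sigma$ is finite.

**Proposition 4.3.1.** *We have $\|\mathcal M_{\rho,\mathcal E}\|\le3^{\deg N}(3d)^n\dim\rho$.*

Theorem 2.1.2 follows from this, together with (2), (5) and Proposition 4.2.3. We prove the proposition in two steps.

#### 4.3.2. Case I: $N=1$ and $\mathcal E$ trivial of rank one

We use the following formula, valid in every characteristic. It rests on an equivariant form of a theorem of Denef and Loeser, and on a dimension inequality for the Thom–Boardman strata of multiplication maps.

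**Proposition 4.3.3** (Ye [Ye, Lemme 5.1.3 and Proposition 5.1.6]). *Let $(V_i)_{i\in I}$ be a finite family of finite-dimensional subspaces of a vector space $V$. Let $\gamma$ be a permutation of $I$ with $V_{\gamma(i)}=V_i$. For a cycle $O$ of $\gamma$, write $V_O=V_i$ for $i\in O$. Let $l$ be a generic linear form on $\operatorname{Sym}V$. Then the alternating trace of $\gamma$ on*
$$H_c^\bullet\Big(\prod_iV_i,\ \mathcal L_\psi\big(l(\textstyle\prod_i(1+v_i))\big)\Big)$$
*equals*
$$\sum_{(n_O)}\Big(\sum_On_O\Big)!\ \prod_O\frac{(-|O|)^{n_O}}{n_O!}\binom{\dim V_O}{n_O},$$
*where $0\le n_O\le\dim V_O$.*

Fix $0\le j\le n$. Let $l_0,\dots,l_j$ be generic affine functions on $M_n$, pulled back to $\mathbb A^n$ by $\sigma$. Put $Y=\{l_1=\dots=l_j=0\}\subset\mathbb A^n$. Let $T_j(\gamma)$ be the alternating trace of $\gamma\in\mathfrak S_n$ on $H_c^\bullet(Y,\mathcal L_\psi(l_0))$. By Lemma 4.1.1,
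$$r_{n-j}(\mathcal M_{\rho,\mathcal E}[n])=\Big|\frac1{n!}\sum_\gamma\operatorname{Tr}\rho(\gamma)\,T_j(\gamma)\Big|.$$

Up to an even shift, this cohomology is that of $\mathcal L_\psi(l_0+\sum_{i=1}^jz_il_i)$ on $\mathbb A^n\times\mathbb A^j$. This is the situation of Proposition 4.3.3. There we take $V_1=\dots=V_n$ to be a line, and $V_0$ a complement of dimension $j$, with $\gamma$ fixing the index $0$. Using the identity
$$\sum_{i=0}^j(-1)^i\binom ji\binom{h+i}h=(-1)^j\binom hj,$$
we obtain
$$T_j(\gamma)=\sum_{h=0}^n(-1)^{h+j}\binom hjN_h(\gamma),\qquad N_h(\gamma)=h!\sum_{|\mathcal O|=h}\ \prod_{O\in\mathcal O}|O|.$$
Here $\mathcal O$ runs over the sets of $h$ cycles of $\gamma$ in $\{1,\dots,n\}$.

The number $N_h(\gamma)$ counts ordered $h$-tuples of points lying in distinct cycles. Any $h$ given distinct points lie in distinct cycles of a random permutation with probability $1/h!$. So the mean of $N_h$ is $\binom nh$, and
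$$\|\mathcal M_{\rho,\mathcal E}\|\le\dim\rho\sum_{h,j}\binom nh\binom hj=3^n\dim\rho.$$

#### 4.3.4. Case II: $\mathcal E$ tame

Let $\mathcal E_0$ be the constant sheaf of rank $d$ on $\mathbb A^1-\{N=0\}$, extended by zero. Then $\mathcal M_{\rho,\mathcal E_0}$ is the sheaf of Case I for the representation $\rho\otimes(\overline{\mathbb Q}_\ell^{\,d})^{\otimes n}$, set equal to zero on $\deg N$ hyperplanes. By excision, (3) and Lemma 4.2.1, each hyperplane costs a factor of at most $3$. This proves the proposition for $\mathcal E_0$.

It remains to show that $\mathcal E$ and $\mathcal E_0$ give the same polar ranks. These ranks are, up to sign, Euler characteristics on affine subspaces of $M_n$, after a twist by $\mathcal L_\psi(l)$.

We use a theorem of Deligne [Il, Théorème 2.1; SY, Proposition 0.2], applied to reductions modulo $\ell$. Let $Y$ be normal and connected, with a normal compactification $\overline Y$. Two lisse sheaves on $Y$ have the same $\chi_c$ if their traces agree on all pro-$p$ subgroups of the inertia groups at points of $\overline Y$.

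Stratify the affine subspace, and discard the locus where $f$ and $N$ have a common root, on which both sheaves vanish. After refining the strata and passing to radicial covers, we may assume that each stratum $Y$ is normal and connected, and that the distinct roots of $f$ form a finite étale cover $\widetilde Y\to Y$.

Let $n_1,\dots,n_s$ be the multiplicities of these roots, and $W\subset\mathfrak S_s$ the group preserving them. Let $x:\widetilde Y\to\mathbb A^1$ be the root map. The sheaf $x^*\mathcal E$ defines a homomorphism $\pi_1(Y)\to\mathrm{GL}_d^s\rtimes W$. The sheaf $\mathcal M_{\rho,\mathcal E}|_Y$ is its composite with the representation
$$\Big(\rho\otimes\bigotimes_i(\overline{\mathbb Q}_\ell^{\,d})^{\otimes n_i}\Big)^{\prod_i\mathfrak S_{n_i}}.$$
To obtain $\mathcal M_{\rho,\mathcal E_0}|_Y$ instead, one replaces each element $(h,w)$ by $(1,w)$.

Let $\overline Y$ be the normalization, in the function field of $Y$, of the closure of its image in $\mathbb P^n=\operatorname{Sym}^n\mathbb P^1$. The universal divisor is finite over $\mathbb P^n$. Hence $x$ extends to a map to $\mathbb P^1$ from the normalization of $\overline Y$ in $\widetilde Y$.

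Take an element of a pro-$p$ subgroup of an inertia group, with image $(h,w)$. If $w^j$ fixes the $i$-th sheet, then the $j$-th power of this element maps under $x$ into a pro-$p$ subgroup of an inertia group on $\mathbb P^1$. It acts trivially on $\mathcal E$, by tameness. So the product of the components of $h$ around each cycle of $w$ is $1$. Thus $(h,w)$ is conjugate to $(1,w)$, and the traces agree. They still agree after the twist by $\mathcal L_\psi(l)$. This proves Proposition 4.3.1. ∎

## 5. Sums of trace functions

The lisse sheaves of Theorem 2.1.1 need not vanish, since they carry the main term. We show by a variance computation that their part of large weight contributes a constant. A subscript $s$ denotes a trace function over $\mathbb F_{q^s}$. Until §5.1, implied constants may depend on everything except $s$.

**Lemma 5.0.1.** *The variance of $S_s$ on $G(\mathbb F_{q^s})$ is $O(q^{sn})$.*

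*Proof.* Expand $t_s=\sum_\chi\hat t(\chi)\chi$ in characters of $G(\mathbb F_{q^s})$. Since $|t_s|\le r^m$, we have $\sum_\chi|\hat t(\chi)|^2\le r^{2m}$. The variance equals
$$\sum_{\chi\ne1}|\hat t(\chi)|^2\,\Big|\sum\nolimits_f^*F_s(f)\chi(f)\Big|^2.$$

Let $\mathcal L_\chi$ be the pullback to $U$ of the Lang sheaf of $\chi$, under $x\mapsto T-x$. Geometrically it is a product of Kummer sheaves $\mathcal L_{\chi_y}(y-x)$ over $y\in R$. If $\chi\ne1$, it is ramified at some $y\in R$, where $\mathcal E$ is lisse.

So $\mathcal E\otimes\mathcal L_\chi$ has compactly supported cohomology only in degree $1$. This group $H$ has dimension $d(m+\deg N-1)$ and weights at most $1$. By the Künneth formula, the inner sum is, up to sign, a Frobenius trace on a direct summand of $H^{\otimes n}\otimes\rho$. It is therefore $O(q^{sn/2})$, uniformly in $\chi$. ∎

**Lemma 5.0.2.** *Let $Y/\mathbb F_q$ be smooth and geometrically connected. Let $D=\sum_ja_j[V_j]$ be an integral combination of distinct irreducible lisse sheaves, each pure of weight $>w$. If the mean square of its trace function on $Y(\mathbb F_{q^s})$ is $O(q^{sw})$, then $D=0$.*

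*Proof.* This is a standard consequence of [De2]. Suppose that $D\ne0$, and let $\omega$ be the largest weight occurring. For $V_i,V_j$ of weight $\omega$, the mean of $q^{-s\omega}\operatorname{Tr}V_i\,\overline{\operatorname{Tr}V_j}$ equals the trace of $\mathrm{Frob}^s$ on the geometric coinvariants of $V_i\otimes V_j^\vee$, up to $O(q^{-s/2})$.

The eigenvalues there have modulus $1$. Since $V_i\otimes V_j^\vee$ is semisimple, the eigenvalue $1$ occurs once if $i=j$, and not at all otherwise. Hence $q^{-s\omega}$ times the mean square has Cesàro limit $\sum a_j^2>0$, the sum being over the $V_j$ of weight $\omega$. This contradicts $\omega>w$. ∎

*Proof of Proposition 2.0.4.* Put $w=n+\delta+1$. By [De2], $\mathcal H^i(K)$ is mixed of weights at most $i$. For $i>w$ it is lisse by Theorem 2.1.1, so its irreducible constituents are pure.

Let $V$ be the sum of those constituents of the $\mathcal H^i(K)$, $i>w$, that have weight $>w$, taken with multiplicity and with sign $(-1)^i$. All remaining Frobenius eigenvalues have weight at most $w$. Theorem 2.1.2 therefore gives
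$$|S_s(\alpha)-\operatorname{Tr}V(\alpha)|\le Bq^{sw/2}\qquad(\alpha\in G(\mathbb F_{q^s})).\tag{6}$$

Consider $D=\mathrm{pr}_1^*V-\mathrm{pr}_2^*V$ on $G\times G$. By (6) and Lemma 5.0.1, its trace function has mean square $O(q^{sw})$. Lemma 5.0.2 gives $D=0$. So $\operatorname{Tr}V$ takes a constant value $S_0$ on $G(\mathbb F_q)$, and (6) with $s=1$ is the assertion. ∎

### 5.1. Applications

*Proof of Corollary 2.0.2.* Apply Theorem 2.0.1 with $N=1$ and $\mathcal E$ trivial of rank one, using (1). Note that $|\langle t\rangle|\le r^m$.

The sum $\sum_f^*\mu(f)$ is the coefficient of $u^n$ in $(1-qu)\prod_{\pi\mid g}(1-u^{\deg\pi})^{-1}$. Its absolute value is at most $q\,2^{n+m}$, which gives the first bound. For the second, the representations $\wedge^i\mathrm{std}$ have total dimension $2^{n-1}$, and $|\sum_f^*\Lambda(f)-q^n|\le m$. ∎

#### 5.1.1. Case I: tame at infinity

Let $a$ be prime to $g$, and let $\chi$ be a primitive character modulo $g$. For $e(a\bar f/g)$ we may take $(r,c)=(1,2)$, and for $\chi(f+a)$ we may take $(r,c)=(1,1)$. Hence
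$$\Big|\sum\nolimits^*_f\Lambda(f)\,e\Big(\frac{a\bar f}g\Big)-\frac{\mu(g)}{\varphi(g)}X\Big|\le2\sqrt q\;X^{1/2+\log_q12}\,|g|^{\log_q8},$$
$$\Big|\sum\nolimits^*_f\Lambda(f)\,\chi(f+a)-\frac{\mu(g)\chi(a)}{\varphi(g)}X\Big|\le2\sqrt q\;X^{1/2+\log_q12}\,|g|^{\log_q6}.$$

Next, suppose that $\mathcal E$ has no geometrically constant quotient. Its $L$-function on $U$ is then a polynomial of degree $h=d(m+\deg N-1)$, with inverse roots of modulus at most $\sqrt q$. For $F=\lambda_{\mathcal E}$, $\mu_{\mathcal E}$ or $\Lambda_{\mathcal E}$, it follows that $|\sum^*_fF(f)|\le2^{n+h}q^{n/2}$. Theorem 2.0.1 then gives, for every infinitame $t$,
$$\sum\nolimits^*_fF(f)t(f)\ll_{q,d,N}X^{1/2+\varepsilon}|g|^\varepsilon,$$
provided $q$ is large in terms of $\varepsilon,d,r,c$. In particular, Frobenius traces at primes cancel against every infinitame trace function with the optimal exponent.

#### 5.1.2. Case II: Kloosterman sums

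Let $g$ be prime, let $k\ge2$ be prime to $p$, and for $f$ prime to $g$ put
$$\mathrm{Kl}_k(f)=\frac{(-1)^{k-1}}{|g|^{(k-1)/2}}\sum_{x_1\cdots x_k\equiv f}e\Big(\frac{x_1+\dots+x_k}g\Big).$$
The Kloosterman sheaf is lisse of rank $k$ on $\mathbb G_m$ and tame at $0$. At $\infty$ it is induced along $\tau\mapsto\tau^k$ from a character of Swan conductor $1$ [Ka, 1.14 and 4.1.1]. After extension by zero, $\mathrm{Kl}_k$ is thus of type $k$, with $r=c=k$.

Theorem 2.0.1 and its corollary give the error term $X^{1/2+1/(2k)+\varepsilon}|g|^\varepsilon$ for large $q$. This exponent is attained.

**Proposition 5.1.3.** *Fix $q$ and $k$. Let $g$ be prime of degree $m\to\infty$, and put $n=k(m-1)$. Then*
$$\Big|\sum\nolimits^*_fd_k(f)\big(\mathrm{Kl}_k(f)-\langle\mathrm{Kl}_k\rangle\big)\Big|\asymp_{q,k}X^{1/2+1/(2k)}.$$

*Proof.* Let $\tau(\chi)=\sum_x\chi(x)e(x/g)$, and let $L_\chi$ be the sum of $\chi$ over the monic polynomials of degree $m-1$. For $\chi\ne1$, the $L$-function of $\chi$ has degree at most $m-1$. Hence $\sum^*_fd_k(f)\chi(f)=L_\chi^k$. Expanding $\mathrm{Kl}_k$ in characters, the sum in the statement becomes
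$$\frac{(-1)^{k-1}}{|g|^{(k-1)/2}(|g|-1)}\sum_{\chi\ne1}\big(\tau(\bar\chi)L_\chi\big)^k.$$

Put $\psi_q(x)=e(x/T)$ for $x\in\mathbb F_q$. The sum of $e(xf/g)$ over monic $f$ of degree $m-1$ equals $q^{m-1}\psi_q(x)$ if $x\in\mathbb F_q$, and vanishes for the other classes $x$ modulo $g$. So for every $\chi$,
$$\tau(\bar\chi)L_\chi=q^{m-1}\sum_{x\in\mathbb F_q^\times}\bar\chi(x)\psi_q(x).$$
By orthogonality, our sum equals
$$\pm X|g|^{-(k-1)/2}\Big(\kappa-\frac{(-1)^k}{|g|-1}\Big),\qquad\kappa=\sum_{\substack{x_i\in\mathbb F_q^\times\\x_1\cdots x_k=1}}\psi_q(x_1+\dots+x_k).$$
We have $\kappa\ne0$, because $\kappa\equiv(q-1)^{k-1}\equiv\pm1$ modulo the prime above $p$ in $\mathbb Z[\zeta_p]$. Finally, $|g|=qX^{1/k}$. ∎
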